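\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand\lk{\operatorname{lk}}
\newcommand\st{\operatorname{st}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Cone{\operatorname{Cone}}
\newcommand\FI{\mathrm{FI}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\sV{\mathsf{V}}
\newcommand\sA{\mathsf{A}}
\newcommand\sS{\mathsf{S}}
\newcommand\sR{\mathsf{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}

\begin{document}
\title{On representation stability for configuration spaces of complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
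We study the symmetric group representations $H_i(F_n(X))$, where $F_n(X)$ is the ordered configuration space of a finite simplicial complex $X$. By cutting $X$ into blocks and modifying the chain complex at each cut, we express their characters, for all $n$ at once, through finitely generated $\FI_m$-modules and regular representations.

As applications, we show that every irreducible multiplicity is eventually polynomial in $n$ when $X$ has no circle component, and we find the form of the generating function of the Betti numbers. For graphs, the first statement is a conjecture of Hainaut, Knudsen and Wawrykow.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

For a space $X$, let
\[F_n(X)=\{(x_1,\dots,x_n)\in X^n\mid x_j\ne x_k\text{ for }j\ne k\}.\]
The symmetric group $\mathbf{S}_n$ acts on $F_n(X)$ and hence on its homology. Given a partition $\lambda$, write $\lambda[n]=(n-|\lambda|,\lambda_1,\lambda_2,\dots)$ for large $n$, and let $V_{\lambda[n]}$ be the corresponding irreducible representation. We are interested in the multiplicity
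\[m_{i,\lambda}(X;n)=\dim\Hom_{\mathbf{S}_n}\big(V_{\lambda[n]},H_i(F_n(X);\QQ)\big)\]
as a function of $n$.

Church \cite{Ch} proved that it is eventually constant for connected orientable manifolds of finite type and dimension at least $2$. Church, Ellenberg and Farb \cite{CEF} explained this by the finite generation of the cohomology as an $\FI$-module, and Tosteson \cite{To} extended their theorem to a class of spaces without local cut points.

Graphs behave differently, since their Betti numbers can grow faster than $n!$ \cite{Gh}. For the trivial representation, eventual polynomiality is due to Ramos \cite{Ra1} for trees and to An, Drummond-Cole and Knudsen \cite{ADK2} for all graphs. Their arguments use a polynomial ring which adds points to edges. In the ordered case, Wawrykow \cite{Wa} showed that the corresponding algebra is not Noetherian, and Church's conclusion is known only in special situations, such as degree one for $3$-connected graphs \cite{Lu}.

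The strongest general result is that of Hainaut, Knudsen and Wawrykow \cite{HKW}, who found the leading asymptotics of the Betti numbers and of many multiplicities. They conjectured that every multiplicity is eventually polynomial \cite[Conjecture~1.11]{HKW}. We prove this in every dimension.

\begin{thm}\label{thm:poly}
Let $X$ be a finite simplicial complex with no component homeomorphic to a circle. Then for every $i\ge0$ and every partition $\lambda$, the function $m_{i,\lambda}(X;n)$ agrees with a polynomial for all large $n$.
\end{thm}

The circle must be excluded. Indeed $H_0(F_n(S^1))$ is the permutation representation on cyclic orders, and counting necklaces gives $m_{0,(2)}(S^1;n)=\lfloor n/2\rfloor-1$.

Theorem~\ref{thm:poly} follows from a statement about all the representations together. Let $e(X)$ be the number of \emph{edges} of $X$, that is, of components of the set of points having a neighborhood homeomorphic to an open interval. Let $\ch$ denote the Frobenius characteristic, summed over $n$, and let $p_1$ be the first power sum.

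\begin{thm}\label{thm:structure}
Let $X$ be as in Theorem~\ref{thm:poly}. For every $i\ge 0$ there are an integer $m$ and finitely generated $\FI_m$-modules $M^+$ and $M^-$ such that
\[\ch H_i(F_\bullet(X);\QQ)=\frac{\ch M^+-\ch M^-}{(1-p_1)^{e(X)}}.\]
\end{thm}

This also determines the form of the Betti numbers, which is left in \cite{HKW} as a question without a conjectured answer.

\begin{thm}\label{thm:betti}
Let $X$ be as in Theorem~\ref{thm:poly}.
\begin{enumerate}
\item For every $i\ge0$ there is a polynomial $P\in\QQ[t,u]$ with
\[\sum_{n\ge0}\dim H_i(F_n(X);\QQ)\,\frac{t^n}{n!}=\frac{P(t,\exp t)}{(1-t)^{e(X)}}.\]
\item If $X$ is a graph, then the same holds over every field. Moreover, a single positive integer annihilates the torsion of $H_i(F_n(X);\mathbb{Z})$ for all $i$ and $n$.
\end{enumerate}
\end{thm}

For the tripod $T_3$ and $i=1$, the series is $\exp t+(2t-1)/(1-t)^3$, so the exponent $e(X)$ cannot be lowered in general. Our proofs give no explicit bound for the start of the polynomial range.

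An and Park \cite{AP} compute the braid groups of a complex by first modifying it near its vertices, then cutting it into elementary pieces, and reassembling the pieces through maps which append a point. We carry out a similar cutting and reassembly on chains. Our main step is a modification that places at a vertex a reservoir of unordered points, which communicates with only one branch at a time. It changes the homology only by terms coming from complexes with fewer such vertices. After the modification a Noetherian algebra acts, and the part which is not finitely generated splits off.

Reservoirs are a variant of the \emph{sinks} of Chettih and L\"utgehetmann \cite{CL}. Ramos \cite{Ra2} showed that $\FI_m$-modules govern graphs all of whose vertices are sinks. The way we assemble the pieces is modelled on polyhedral products \cite{BBCG}.

Section~2 contains the algebraic background and a chain model for $F_n(X)$. The modification is introduced in Section~3, and the pieces are decomposed in Section~4. The three theorems are proved in Section~5.

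\section{Configuration spaces of complexes}

Coefficients are rational until Section~\ref{sec:graphs}. Chain complexes lie in nonnegative degrees.

\subsection{Symmetric sequences}
A \emph{symmetric sequence} $M$ is a functor from finite sets and bijections to vector spaces. Equivalently, it is a sequence of $\mathbf{S}_n$-representations $M_n$, and we call $n$ the \emph{weight}. It is \emph{finite} if its total dimension is finite. By Maschke's theorem every symmetric sequence is projective. The tensor product is
\[(M\otimes N)(J)=\bigoplus_{J=J'\sqcup J''}M(J')\otimes N(J''),\]
and $\ch(M\otimes N)=\ch M\cdot\ch N$. All algebras and modules are taken with respect to this product.

Let $\sV$ be $\QQ$ in weight one. We write its elements as $a,b$ and regard them as labels of points. Let $\sA$ and $\sS=\QQ\oplus\bar\sS$ be the tensor algebra and the symmetric algebra on $\sV$. Thus $\sA_n$ is the regular representation, $\sS_n$ is the trivial one, and $\ch\sA=(1-p_1)^{-1}$.

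An \emph{$\FI_m$-module} is a module over $\sS^{\otimes m}$, and an $\FI$-module is the case $m=1$. It is \emph{finitely generated} if it is a quotient of $\sS^{\otimes m}\otimes W$ with $W$ finite.

\begin{thm}\cite{Sn,SS}\label{thm:SS}
Over any Noetherian coefficient ring, a submodule of a finitely generated $\FI_m$-module $M$ is finitely generated. Over a field, $\sum_n\dim M_n\,t^n/n!$ lies in $\QQ[t,\exp t]$.
\end{thm}

\begin{defn}
Let $\mathcal{R}$ be the ring of differences $\ch M^+-\ch M^-$, where $M^\pm$ are finitely generated $\FI_m$-modules for some $m$. A symmetric sequence is \emph{small} if its character lies in $\mathcal{R}$. A graded one is small if it is small in each degree.
\end{defn}

\begin{lem}\label{lem:coinv}
Let $M$ be a finitely generated $\FI_m$-module and let $\mu$ be a partition of $r$. Then $\bigoplus_k\Hom_{\mathbf{S}_r}(V_\mu,(M_{r+k})_{\mathbf{S}_k})$ is a finitely generated graded module over $\QQ[y_1,\dots,y_m]$.
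\end{lem}
\begin{proof}
The variable $y_j$ acts by adding an unlabelled point through the $j$th factor $\sS$. The construction is exact, so we may take $M=\sS^{\otimes m}\otimes W$ with $W$ finite. Then all but boundedly many of the $k$ unlabelled points lie in the factors $\sS$.
\end{proof}

Expanding the Jacobi--Trudi determinant along its first row gives
\begin{equation}\label{eq:JT}
s_{\lambda[n]}=\sum_{j\ge0}(-1)^j\,h_{n-|\lambda|+j}\,s_{\lambda/(1^j)},
\end{equation}
where the number of terms does not depend on $n$. In particular $\bigoplus_{n\ge N}V_{\lambda[n]}$ is small.

\subsection{Essential vertices and blocks}
By the K\"unneth formula, it suffices to prove our theorems for connected $X$. The case of a point is trivial, so we assume that $X$ is connected and is neither a point nor a circle.

\begin{defn}
A vertex is \emph{essential} if its link is disconnected and is not a pair of points. Let $Z$ be the set of essential vertices. A \emph{block} is a component of $X\setminus Z$. An \emph{end} $h$ at $v\in Z$ is a component $L_h$ of $\lk(v)$.
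\end{defn}

In $X\setminus Z$, the points with a $0$-dimensional link form an open set. So do the remaining points, whose links are connected and of positive dimension. Hence a block is either an interval, and we call it \emph{thin}, or it consists of points of the second kind, and we call it \emph{thick}. There are $e(X)$ thin blocks.

Each end belongs to one block, and it is called thin or thick accordingly. An essential vertex has at least two ends, and at least three if all of them are thin.

The next theorem is due to Tosteson. We recall the argument in the form we need.

\begin{thm}\cite{To}\label{thm:tosteson}
Let $Y$ be a connected space obtained from a finite complex by deleting some vertices. Suppose that the link of every point of $Y$ is connected and of positive dimension. Then $H^i(F_\bullet(Y))$, with the maps induced by forgetting points, is a finitely generated $\FI$-module.
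\end{thm}
\begin{proof}
For a simple graph $G$ on a finite set $J$, let $\Delta_G\subset Y^J$ be the locus where adjacent coordinates agree. By Mayer--Vietoris, $H^*(F_J(Y))$ is computed by a complex assembled from the cochains of the pairs $(Y^J,Y^J\setminus\Delta_G)$, with degrees lowered by the number of edges of $G$.

Filter this complex by the partition of $J$ into components of $G$. The connected graphs on $j$ vertices form a complex with homology only at $j-1$ edges, as it computes the homology of the partition lattice. So we obtain a spectral sequence of $\FI$-modules whose first page is a sum over partitions of $J$. A part of size $j$ contributes a finite-dimensional tensor factor, namely copies of $H^*(Y^j,Y^j\setminus\Delta)$ lowered in degree by $j-1$. Here $\Delta\cong Y$ is the thin diagonal.

Along an open simplex $\sigma$ of $\Delta$ of dimension $s$, the normal slice is $\mathbb{R}^{s(j-1)}$ times $j$ copies of the cone on $\lk(\sigma)$. That link is connected if $s=0$ and nonempty if $s=1$. So the local cohomology, and hence $H^*(Y^j,Y^j\setminus\Delta)$, vanishes below degree $2(j-1)$.

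It follows that in total degree $i$, all but at most $2i$ elements of $J$ are singleton parts carrying the class $1\in H^0(Y)$. The first page is therefore finitely generated in each degree, and Theorem~\ref{thm:SS} finishes the proof.
\end{proof}

\subsection{Appending a point}
Subdivide $X$ so that the vertices of $Z$ have disjoint closed stars. Identify the closed star of $v$ with $\lk(v)\times[0,\infty]$, with $\lk(v)\times\infty$ collapsed to $v$.

For an end $h$, consider the pairs consisting of a length $t\ge0$ and a labelled configuration in $L_h\times(0,t)$. Concatenation makes their singular chains into a differential graded algebra $\cA_h$. We have $H_*(\cA_h)=\sA$ if $h$ is thin, and $H_0(\cA_h)=\sS$ if $h$ is thick. For a chain $\ell$ in $L_h$, let $\ell(a)\in\cA_h$ be the chain of one-point configurations at height $1/2$, with label $a$ and $t=1$. When $\ell$ is a chosen basepoint of $L_h$, we write $a_h$ for $\ell(a)$.

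For a block $K$, consider the configurations in $K$ together with a number $t_h\ge0$ for each end $h$ of $K$, such that no point lies in $L_h\times[t_h,\infty)$. Let $\cP_K$ be the chains on this space. Forgetting the $t_h$ gives a quasi-isomorphism $\cP_K\to C_*(F_\bullet(K))$.

The algebra $\cA_h$ acts on $\cP_K$ by inserting a configuration in $L_h\times(t_h,t_h+t)$ and replacing $t_h$ by $t_h+t$. We order its multiplication so that this is a left action. The actions of distinct ends commute. Put $\cP=\bigotimes_K\cP_K$ and $\cA_v=\bigotimes_{h\text{ at }v}\cA_h$.

Represent $\widetilde H_*(\lk(v))$ by cycles, using differences of basepoints in degree $0$ and cycles supported on a single $L_h$ in positive degrees. Define a right $\cA_v$-module
\[\cC_v=\Cone\big(\sV\otimes\widetilde H_*(\lk(v))\otimes\cA_v\longrightarrow\cA_v\big),\qquad a\otimes\ell\otimes w\longmapsto\ell(a)w.\]
For $I\subset Z$, put
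\[X_I=(X\setminus Z)\cup I,\qquad \cA_I=\bigotimes_{v\in I}\cA_v,\qquad \cM_I=\Big(\bigotimes_{v\in I}\cC_v\Big)\otimes_{\cA_I}\cP.\]

The following is a chain-level form of the decomposition in \cite[Section~5]{AP}. For graphs it is a version of the \'Swi\k{a}tkowski complex \cite{Sw,ADK1,HKW}.

\begin{prop}\label{prop:model}
There are quasi-isomorphisms $\cM_I\to C_*(F_\bullet(X_I))$, compatible with inclusions of the sets $I$. This holds more generally for any set $Z$ of vertices with disjoint closed stars.
\end{prop}
\begin{proof}
Take a configuration in $X\setminus Z$ with numbers $t_h$, and a labelled point $(z,u)\in L_h\times[0,\infty]$ of the closed star of $v$. We may add this point to the configuration at $(z,t_h+\frac12+u)$. For $u=0$ this is the action of $z(a)$, and for $u=\infty$ the point is at $v$. We can do this at all vertices of a subset $U\subset I$ at once. Send the generator $a\otimes\ell$ of $\cC_v$ to the cone on $\ell$. Cross products then define the chain map, compatibly in $I$.

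Filter the source by $|U|$, and the target by the open sets in which at most $j$ vertices of $I$ are occupied. Consider the stratum in which exactly the vertices of $U$ are occupied, by specified labels. It has a neighborhood which is open in $\prod_{v\in U}\st(v)\times F_\bullet(X\setminus Z)$. By excision, the homology of the $j$th filtration quotient is
\[\bigoplus_{|U|=j}\ \bigotimes_{v\in U}\big(\sV\otimes H_*(\st(v),\st(v)\setminus v)\big)\otimes H_*(F_\bullet(X\setminus Z)).\]
Since $H_*(\st(v),\st(v)\setminus v)=\widetilde H_{*-1}(\lk(v))$, our map is a quasi-isomorphism on each filtration quotient.
\end{proof}

\section{Modifications at essential vertices}

We replace $\cC_v$ by a module with a commuting action of $\sS$, the reservoir. All right modules in this section are free as graded modules. Quasi-isomorphisms between them are therefore homotopy equivalences.

\subsection{Open and capped ends}
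We call the bimodule $\sS\otimes\cA_h$ the \emph{closed} end, and we enlarge it in two ways.

\begin{lem}\label{lem:open}
For each end $h$ there is a differential graded $(\sS,\cA_h)$-bimodule
\[\cO_h=\sS\otimes(\QQ\oplus T_h^o)\otimes\cA_h\]
containing the closed end, with the following properties.
\begin{enumerate}
\item $T_h^o$ lies in positive degrees and is finite in each degree. Its degree one part is $\sV$, and the boundary of $a\in\sV$ is $a\otimes1-1\otimes a_h$.
\item If $h$ is thin, then $\sS\otimes1\to\cO_h$ is a quasi-isomorphism. If $h$ is thick, then $1\otimes\cA_h\to\cO_h$ is a quasi-isomorphism.
\item As a right module, $\cO_h/(\sS\otimes\cA_h)$ is homotopy equivalent to $U_h[1]\otimes\cA_h$, where $U_h=\sS\otimes\sV$ if $h$ is thin and $U_h=\bar\sS$ if $h$ is thick.
\end{enumerate}
\end{lem}
\begin{proof}
If $h$ is thin, take $T_h^o=\sV[1]$. The map
\[\sS\otimes\sV\otimes\sA\to\sS\otimes\sA,\qquad s\otimes a\otimes w\mapsto sa\otimes w-s\otimes aw\]
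is injective, as one sees from the longest words $w$. Its cokernel is $\sS$. This proves (2), and the other claims are immediate.

If $h$ is thick, let $\Lambda=\QQ\oplus T_h^o$ be the symmetric coalgebra on $\sV[1]$. Its weight $j$ part is the sign representation, in degree $j$. We construct a twisting cochain $\tau\colon\Lambda\to\cA_h$ with $\tau(a)=a_h$, by induction on the weight. We use only configurations lying over a fixed arc of $L_h$ through the basepoint. The obstruction in weight $j\ge2$ is then an equivariant map from the sign representation to $H_{j-2}(F_j(\mathbb{R}^2))$. It is zero, because the sign representation does not occur in $H_*(F_j(\mathbb{R}^2);\QQ)$ for $j\ge2$ \cite{LS}.

Let $\cO_h=\sS\otimes\Lambda\otimes\cA_h$, twisted by the Koszul differential on the left and by $\tau$ on the right. Filtering by the weight of the last factor reduces (2) to the acyclicity of the Koszul complex $\sS\otimes\Lambda$ in positive weights. Finally, (3) follows from (2) and the splitting $\sS\otimes\cA_h=\cA_h\oplus(\bar\sS\otimes\cA_h)$.
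\end{proof}

We call $\cO_h$ the \emph{open} end. The \emph{capped} end is
\[\sS\otimes\Cone\big(\sV\otimes\widetilde H_*(L_h)\otimes\cA_h\to\cA_h\big)=\sS\otimes(\QQ\oplus T_h^c)\otimes\cA_h.\]
For a thin end it equals the closed end.

Glue the open and capped ends along the closed end. The result is
\[\mathcal{W}_h=\sS\otimes T_h\otimes\cA_h,\qquad T_h=\QQ\oplus T_h^o\oplus T_h^c.\]
We say that the three summands of $T_h$ have \emph{type} $0$, $o$ and $c$. Order the types by $0<o$ and $0<c$. The differential never increases the type.

\begin{defn}
Form the tensor product over $\sS$ of the $\mathcal{W}_h$, for all ends $h$ at $v$. Let $\cC'_v$ be the subcomplex in which at most one factor has nonzero type. It is an $(\sS,\cA_v)$-bimodule. For $I\subset Z$, put $\cM'_I=\big(\bigotimes_{v\in I}\cC'_v\big)\otimes_{\cA_I}\cP$.
\end{defn}

\subsection{The effect of the modification}
Let $\mu\colon\sS\otimes H_0(\cA_v)\to\sS$ be the map which forgets the positions of all points.

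\begin{lem}\label{lem:tripod}
If $v$ is essential, then $\mu$ induces an isomorphism $H_0(\cC_v)\cong\sS$.
\end{lem}
\begin{proof}
The right $H_0(\cA_v)$-module $H_0(\cC_v)$ is generated by one element $\epsilon$, subject to $\epsilon a_h=\epsilon a_{h'}$. Letters at distinct ends commute. By induction, $\epsilon w_h=\epsilon\bar w_{h'}$ for every word $w$ and all $h\neq h'$, where $\bar w$ is the reversed word. So the module is spanned by words at any one chosen end.

If some end is thick, we choose that end and are done. Otherwise there are three ends $1,2,3$, and
\[\epsilon a_1b_1=\epsilon a_2b_1=\epsilon b_1a_2=\epsilon b_3a_2=\epsilon a_2b_3=\epsilon a_1b_3=\epsilon b_3a_1=\epsilon b_1a_1.\]
This is the exchange of two points on a tripod. Any prefix of a word at end $1$ can be moved to end $2$, where it commutes with the rest of the word. So any two adjacent letters can be exchanged.
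\end{proof}

\begin{prop}\label{prop:schanuel}
For each essential vertex $v$ there are small graded symmetric sequences $N_v$, $N'_v$ and a homotopy equivalence of right $\cA_v$-modules
\[\cC_v\oplus(N_v\otimes\cA_v)\simeq\cC'_v\oplus(N'_v\otimes\cA_v).\]
\end{prop}
\begin{proof}
The argument is that of Schanuel's lemma. We write both modules as cones of maps into $Q=\sS\otimes\cA_v$.

By Lemma~\ref{lem:open}(3), we have $\cC'_v\simeq\Cone(f'\colon U'\otimes\cA_v\to Q)$, where
\[U'=\bigoplus_hU_h\ \oplus\ \big(\sS\otimes\sV\otimes H_{>0}(\lk(v))\big).\]
The image of $f'$ in $H_*(Q)$ is generated, as a right module, by its degree zero part and the classes $s\otimes\ell(a)$ with $\deg\ell>0$. The degree zero part is $\ker\mu$, since the relations $sa\otimes w=s\otimes a_hw$ move every point into the reservoir.

For an end $h$, choose a map $\sigma_h$ from $\sS$ to the $0$-chains of $\cA_h$ which splits $\mu$. Fix one end $h_0$, and put
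\[U=\bar\sS\oplus\big(\sV\otimes\widetilde H_*(\lk(v))\big).\]
Define $f\colon U\otimes\cA_v\to Q$ by $s\mapsto s\otimes1-1\otimes\sigma_{h_0}(s)$ and $a\otimes\ell\mapsto1\otimes\ell(a)$. The summand $\bar\sS$ cancels, so $\Cone(f)\simeq\cC_v$. By Lemma~\ref{lem:tripod}, the image of $f$ in $H_0(Q)$ is also $\ker\mu$.

Now let $\ell$ be a cycle of positive degree in $L_h$, and choose another end $h'$ at $v$. Modulo the submodule generated by $\ker\mu$,
\[s\otimes\ell(a)\equiv1\otimes\sigma_{h'}(s)\ell(a)=(1\otimes\ell(a))\,\sigma_{h'}(s).\]
Hence $f$ and $f'$ have the same image in $H_*(Q)$.

The generators $U'$ are therefore attached to $\Cone(f)$ along boundaries. Since $U'$ is projective, the cone of $(f,f')$ is isomorphic to $\Cone(f)\oplus(U'[1]\otimes\cA_v)$. By symmetry it is also isomorphic to $\Cone(f')\oplus(U[1]\otimes\cA_v)$. Take $N_v=U'[1]$ and $N'_v=U[1]$.
\end{proof}

\section{Decompositions of blocks}\label{sec:blocks}

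Fix $I\subset Z$ and let $\sR=\sS^{\otimes I}$, with one factor for each reservoir. Then $\cM'_I$ is a complex of $\sR$-modules. In this section we consider only the ends at vertices of $I$.

\subsection{Assembling the blocks}
For a block $K$, let $\Pi_K$ be the finite poset of assignments of a type to each end of $K$. A \emph{diagram} is a functor from $\Pi_K$ to $\sR$-modules. A complex of diagrams has \emph{finite type} if each homology module at each $p\in\Pi_K$ is finitely generated. By Theorem~\ref{thm:SS}, such a complex has a projective resolution which is finitely generated in each degree.

Tensoring $\cP_K$ with the bimodules $\mathcal{W}_h$ of its ends gives a complex of free $\sR$-modules
\[\sR\otimes\bigotimes_{h\text{ of }K}T_h\otimes\cP_K.\]
Let $E_K(p)$ be the subcomplex spanned by the summands of type at most $p$. Then $E_K$ is a complex of projective diagrams.

Call $p=(p_K)\in\prod_K\Pi_K$ \emph{admissible} if at most one end at each vertex has nonzero type. By the definition of $\cC'_v$,
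\begin{equation}\label{eq:assemble}
\cM'_I=\operatorname*{colim}_{p\text{ admissible}}\ \bigotimes_KE_K(p_K),
\end{equation}
where the tensor product is over $\sR$.

The right side of \eqref{eq:assemble} is defined for any complexes of projective diagrams, and we call it their \emph{assembly}. It is additive in each variable, so it preserves homotopy equivalences and mapping cones. It commutes with tensoring a variable by a symmetric sequence. It also preserves finite generation in each degree. For complexes which are not projective, we assemble projective resolutions.

Say that two complexes of diagrams are \emph{$q$-equivalent} if their truncations $\tau_{\le q}$ are isomorphic in the derived category. The cone of $E\to\tau_{\le q}E$ has a projective resolution in degrees at least $q+2$. Hence replacing the $E_K$ by $q$-equivalent complexes does not change the homology of the assembly in degrees at most $q$.

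\subsection{The open part and the remainder}
Let $E'_K\subset E_K$ be the subdiagram which equals $E_K(p)$ when $p$ has an open end, and is zero otherwise. If no end is open, then the reservoirs do not enter the differential. Therefore
\[E_K/E'_K=\sR\otimes D_K,\]
where $D_K$ is a diagram of complexes of symmetric sequences, which vanishes at the types having an open end.

Suppose that $K$ is thick and $p$ has no open end. Let $K_p$ be $K$ with a separate cone point added at each capped end. Proposition~\ref{prop:model}, applied to the end compactification of $K$, gives quasi-isomorphisms $D_K(p)\to C_*(F_\bullet(K_p))$ natural in $p$. Theorem~\ref{thm:tosteson} applies to each $K_p$.

\begin{lem}\label{lem:finite}
The complex $E'_K$ has finite type.
\end{lem}
\begin{proof}
Let $h$ be an open end of $p$. Filter $E_K(p)$ by the degrees of the factors $T$ at the other open ends. These factors are finite in each degree, so we may assume that $h$ is the only open end.

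If $K$ is thin, then $\cP_K\simeq\cA_h$, and Lemma~\ref{lem:open}(2) gives $E_K(p)\simeq\sR$.

Let $K$ be thick, and let $p'$ be $p$ with $h$ closed. By Lemma~\ref{lem:open}(1) and (2),
\[H_i(E_K(p))=\sR\otimes_\sS H_i(F_\bullet(K_{p'})),\]
where $\sS$ acts on the last factor by appending points at $h$.

Up to homotopy, appending different labels commutes, forgetting an appended label undoes its appending, and forgetting any other label commutes with it. So $H_i(F_\bullet(K_{p'}))$ is an $\FI\sharp$-module in the sense of \cite{CEF}. Its dimension grows polynomially by Theorem~\ref{thm:tosteson}. An $\FI\sharp$-module of polynomial growth over a field is finitely generated as an $\FI$-module \cite[Section~4.1]{CEF}.
\end{proof}

Let $\mathcal{D}$ be the bounded derived category of functors from $\Pi_K$ to finite-dimensional vector spaces.

\begin{lem}\label{lem:frozen}
For every $q$, the complex $\tau_{\le q}D_K$ is isomorphic in the derived category to a finite sum $\bigoplus_\alpha D_\alpha\otimes G_\alpha$ with $D_\alpha\in\mathcal{D}$. If $K$ is thin, then there is one summand and $G_\alpha=\sA$. If $K$ is thick, then every $G_\alpha$ is small.
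\end{lem}
\begin{proof}
If $K$ is thin, then $D_K$ is constant on the types with no open end, and its value there is quasi-isomorphic to $\sA$.

If $K$ is thick, replace $D_K(p)$ by $C_*(F_\bullet(K_p))$. Write the weight $n$ part of the truncation as $\bigoplus_\lambda D_{\lambda,n}\otimes V_{\lambda[n]}$, with $D_{\lambda,n}\in\mathcal{D}$. By Theorem~\ref{thm:tosteson} and Pieri's rule, only finitely many $\lambda$ occur.

For a partition $\mu$ of $r$, consider the objects
\[\Hom_{\mathbf{S}_r\times\mathbf{S}_k}\big(V_\mu\boxtimes\QQ,\ \tau_{\le q}C_*(F_{r+k}(K_p))\big)\in\mathcal{D}.\]
Forgetting the last point maps the object for $k+1$ to the object for $k$, naturally in $p$. On cohomology this map is multiplication by $y_1$ in Lemma~\ref{lem:coinv}, with $m=1$. It is therefore an isomorphism for large $k$.

The category $\mathcal{D}$ has the Krull--Schmidt property, so direct summands can be cancelled. By \eqref{eq:JT}, the isomorphism class of $D_{\lambda,n}$ is then independent of $n$ for large $n$. We may thus take each $G_\alpha$ to be a single irreducible representation or a sum $\bigoplus_{n\ge N}V_{\lambda[n]}$.
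\end{proof}

\subsection{Splitting}

\begin{prop}\label{prop:split}
For every $q$, the complex $E_K$ is $q$-equivalent to a finite sum $\bigoplus_\beta E_\beta\otimes G_\beta$, where each $E_\beta$ has finite type. Each $G_\beta$ is small or, if $K$ is thin, of the form $\sA_{>N}=\bigoplus_{n>N}\sA_n$.
\end{prop}
\begin{proof}
In the derived category, $E_K$ is the fiber of a map $\sR\otimes D_K\to E'_K[1]$. Put $E'=\tau_{\le q}E'_K$. The composite to $E'[1]$ factors through $\sR\otimes\tau_{\le q+1}D_K$. By Lemma~\ref{lem:frozen}, we obtain a map
\[\delta\colon\bigoplus_\alpha D_\alpha\otimes\sR\otimes G_\alpha\longrightarrow E'[1].\]
By the five lemma, the fiber of $\delta$ is $q$-equivalent to $E_K$.

Choose a finite projective resolution of $D_\alpha$ by finite-dimensional functors, and let $M_\alpha=H_0\Hom_{\Pi_K}(D_\alpha,E'[1])$ be computed with it. This $\Hom$ complex is built from finitely many shifts of the complexes $E'(p)$. So $M_\alpha$ is a finitely generated $\sR$-module, by Lemma~\ref{lem:finite} and Theorem~\ref{thm:SS}.

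Since $G_\alpha$ is projective, the component of $\delta$ indexed by $\alpha$ is the same as a map of $\sR$-modules
\[\delta_\alpha\colon\sR\otimes G_\alpha\longrightarrow M_\alpha.\]
Its image is finitely generated. Hence for large $N$ the image is generated by $(G_\alpha)_{\le N}$, the part of weight at most $N$. By projectivity there is a map
\[g_\alpha\colon\sR\otimes(G_\alpha)_{>N}\to\sR\otimes(G_\alpha)_{\le N}\]
with $\delta_\alpha g_\alpha=\delta_\alpha$ on $\sR\otimes(G_\alpha)_{>N}$. Extend $g_\alpha$ by zero on the other summand. Then $1-g_\alpha$ is an automorphism of $\sR\otimes G_\alpha$, and $\delta_\alpha(1-g_\alpha)$ vanishes on $\sR\otimes(G_\alpha)_{>N}$.

It follows that the fiber of $\delta$ is
\[E_0\ \oplus\ \bigoplus_\alpha(D_\alpha\otimes\sR)\otimes(G_\alpha)_{>N},\]
where $E_0$ is the fiber of the restriction of $\delta$ to the finite parts $(G_\alpha)_{\le N}$. The complex $E_0$ and the complexes $D_\alpha\otimes\sR$ have finite type. Removing finitely many weights from a small sequence leaves it small, so we are done.
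\end{proof}

\section{Applications -- Multiplicities and Betti numbers}

\subsection{Characters}
\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Put $e=e(X)$. Apply Proposition~\ref{prop:split} to every block, with $q=i$, and assemble by \eqref{eq:assemble}. We find that $H_i(\cM'_I)$ is a finite direct sum of terms
\begin{equation}\label{eq:terms}
M\otimes\bigotimes_KG_K.
\end{equation}
Here $M$ is a finitely generated $\FI_{|I|}$-module. Each $G_K$ is small, except that a thin block may contribute a factor $\sA_{>N}$. Since $(1-p_1)\ch\sA_{>N}=p_1^{N+1}$, we obtain
\[(1-p_1)^e\ch H_i(\cM'_I)\in\mathcal{R}\qquad\text{for all $i$ and $I$}.\]

Next, tensor the equivalences of Proposition~\ref{prop:schanuel} over $v\in I$, and then tensor with $\cP$ over $\cA_I$. By Proposition~\ref{prop:model},
\begin{equation}\label{eq:compare}
\bigoplus_{J\subset I}\Big(\bigotimes_{v\in I\setminus J}N_v\Big)\otimes H_*(F_\bullet(X_J))\ \cong\ \bigoplus_{J\subset I}\Big(\bigotimes_{v\in I\setminus J}N'_v\Big)\otimes H_*(\cM'_J).
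\end{equation}
The term $J=I$ on the left is $H_*(F_\bullet(X_I))$, and the $N_v$, $N'_v$ are small. By induction on $|I|$, we conclude that $(1-p_1)^e\ch H_i(F_\bullet(X_I))\in\mathcal{R}$ for all $i$. Taking $I=Z$ proves the theorem.
\end{proof}

\subsection{Multiplicities and Betti numbers}
\begin{proof}[Proof of Theorem~\ref{thm:poly}]
For a symmetric series $f$, introduce one more variable $t$ and expand
\[f(t,x_1,x_2,\dots)=\sum_\mu f_\mu(t)\,s_\mu(x),\qquad f_\mu(t)=\sum_k\langle f,h_ks_\mu\rangle\,t^k.\]
This substitution is a ring homomorphism. So the series $f$ for which every $f_\mu$ lies in $\QQ[t,(1-t)^{-1}]$ form a ring.

That ring contains $\mathcal{R}$, by Lemma~\ref{lem:coinv}. It also contains $(1-p_1)^{-1}$, which becomes $\sum_rp_1(x)^r/(1-t)^{r+1}$. By Theorem~\ref{thm:structure}, it contains $f=\ch H_i(F_\bullet(X))$.

Thus $\langle f,h_ks_\mu\rangle$ is eventually polynomial in $k$, for every $\mu$. By \eqref{eq:JT}, so is $m_{i,\lambda}(X;n)=\langle f,s_{\lambda[n]}\rangle$ as a function of $n$.
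\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:betti}~(1)]
Set $p_1=t$ and all other power sums equal to zero. This sends $\ch M$ to $\sum_n\dim M_n\,t^n/n!$. Now apply Theorems~\ref{thm:structure} and~\ref{thm:SS}.
\end{proof}

\begin{rmk}
For graphs satisfying the hypotheses of \cite[Theorem~1.3]{HKW}, the asymptotic formula given there now computes the degree and the leading coefficient of the polynomial in Theorem~\ref{thm:poly}.
\end{rmk}

\subsection{Graphs}\label{sec:graphs}
\begin{proof}[Proof of Theorem~\ref{thm:betti}~(2)]
Let $X$ be a graph, and take coefficients in $\mathbb{Z}$ or in a field. All links are discrete and all blocks are thin. Proposition~\ref{prop:model} holds as stated, and it shows that the homology vanishes above degree $|Z|$.

For thin blocks, Section~\ref{sec:blocks} uses only Theorem~\ref{thm:SS} and the projectivity of $\sA$ and of the chain groups of $\cP_K$. These consist of free $\mathbf{S}_n$-modules. So \eqref{eq:terms} remains valid, and each $G_K$ is the coefficient ring or some $\sA_{>N}$.

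In Proposition~\ref{prop:schanuel}, characteristic zero was needed to choose the maps $\sigma_h$ and to make $U$ and $U'$ projective. To avoid it, forget the symmetric group actions and regard our sequences as functors on totally ordered finite sets and order-preserving bijections. The same formula defines a symmetric tensor product there, and forgetting preserves it. Any sequence of free modules is now projective. Hence \eqref{eq:compare} holds in each weight as an isomorphism of graded modules, with $N_v$ and $N'_v$ free.

Over a field, the exponential generating functions of $N_v$, $N'_v$ and of the modules $M$ in \eqref{eq:terms} lie in $\QQ[t,\exp t]$. That of $\sA_{>N}$ is $t^{N+1}/(1-t)$. The induction in the proof of Theorem~\ref{thm:structure} gives the required form.

Over $\mathbb{Z}$, the torsion elements of $M$ form a submodule. It is finitely generated by Theorem~\ref{thm:SS}, so one positive integer annihilates it. Only finitely many modules $M$ occur in degrees at most $|Z|$, and the other tensor factors on the right of \eqref{eq:compare} are free abelian. Since $H_*(F_n(X);\mathbb{Z})$ is a direct summand of that side for $I=Z$, its torsion has an exponent bounded independently of $n$.
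\end{proof}

\end{document}
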